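\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\Cone}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Mh}{\widehat{M}}
\newcommand{\eps}{\varepsilon}

\title{Dynamical coherence is not a closed property in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a smooth path of partially hyperbolic diffeomorphisms of a closed $3$-manifold along which dynamical coherence is lost. On one side of a critical parameter the maps are stably dynamically coherent. At that parameter no foliation is tangent to the centre direction, and on the other side this failure is robust. This answers questions of Potrie and of Martinchich.

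\medskip
\noindent\textbf{Keywords:} Partial hyperbolicity, Dynamical coherence, Plaque expansivity.
\end{abstract}

\maketitle

\section{Introduction}

The classification of partially hyperbolic systems relies on foliations tangent to the centre direction. Such foliations need not exist, even when the centre is one-dimensional \cite{HHU,BGHP}. In several classes of systems, however, their existence is known to be unaffected by deformations of the map \cite{FPS,Mar}. In this paper, we show that this is not a general phenomenon. In dimension three, a centre foliation can be destroyed along a smooth path of partially hyperbolic diffeomorphisms.

We first fix terminology. A diffeomorphism $f$ of a closed $3$-manifold $M$ is \emph{partially hyperbolic} if there are a continuous $Df$-invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into line bundles and an integer $n>0$ such that
\[
\|Df^nv^s\|<\min\{1,\|Df^nv^c\|\}\leq\max\{1,\|Df^nv^c\|\}<\|Df^nv^u\|
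\]
for all unit vectors $v^s,v^c,v^u$ of the respective bundles at a common point. It is \emph{absolutely} partially hyperbolic if the three rates are separated by constants which do not depend on the point. Write $E^{cs}=E^s\oplus E^c$ and $E^{cu}=E^c\oplus E^u$. Foliations are taken to be continuous, with $C^1$ leaves.

The map $f$ is \emph{dynamically coherent} if there are invariant foliations tangent to $E^{cs}$ and $E^{cu}$. Their intersection is then an invariant centre foliation. A bundle is \emph{uniquely integrable} if it is tangent to a foliation and every $C^1$ curve tangent to it lies in a leaf. An invariant foliation is \emph{plaque expansive} if there is $\eps>0$ with the following property: any two $\eps$-pseudo-orbits which jump only within plaques, and which stay $\eps$-close for all time, begin in a common plaque. By \cite[Theorem 7.1]{HPS}, a normally hyperbolic foliation which is plaque expansive persists under $C^1$-small perturbations of the map, and the perturbed system is leaf conjugate to the original.

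Potrie asked whether a connected component of the space of partially hyperbolic diffeomorphisms of a $3$-manifold can contain both coherent and incoherent maps \cite[\S5.2]{Pot}. Martinchich asked whether a plaque expansive centre foliation always persists throughout the connected component of the map \cite[Question 1]{Mar}. He proved that it does for discretized Anosov flows and for uniformly compact one-dimensional centre foliations, and knew of no exception with one-dimensional centre. Persistence also holds in the component of a linear Anosov map of a torus \cite{FPS}. Our main result settles both questions.

\begin{theorem}\label{thm:main}
There is a closed $3$-manifold on which a $C^\infty$ limit of dynamically coherent diffeomorphisms is partially hyperbolic and has no centre foliation. Moreover, one connected component of the partially hyperbolic diffeomorphisms of this manifold contains a non-empty $C^1$-open set of coherent, plaque expansive maps and a non-empty $C^1$-open set of maps with no centre foliation.
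\end{theorem}

The examples are explicit. In Section \ref{sec:blocks} we define a graph manifold $M$ and a smooth family of $C^\infty$ diffeomorphisms $f_t:M\to M$ for $-1/K\leq t\leq 1/2$, where $K$ is a large constant. The next three results describe this family.

\begin{theorem}\label{thm:ph}
Each $f_t$ is absolutely partially hyperbolic. For $t\geq0$, it is chain transitive.
\end{theorem}

In particular, the limiting map $f_0$ has no attracting or repelling torus, which is the source of incoherence in \cite{HHU}. For positive parameters the invariant foliations are well behaved.

\begin{theorem}\label{thm:coherent}
For $t>0$, the bundles $E^{cs}$, $E^{cu}$ and $E^c$ of $f_t$ are uniquely integrable, and the three foliations are plaque expansive. Hence every diffeomorphism $C^1$-close to $f_t$ is dynamically coherent and leaf conjugate to $f_t$.
\end{theorem}

All three foliations disappear at $t=0$.

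\begin{theorem}\label{thm:incoherent}
For $t\leq0$, none of the bundles $E^{cs}$, $E^{cu}$ and $E^c$ of $f_t$ is tangent to a foliation, whether invariant or not. For $t<0$, the same is true of every diffeomorphism $C^1$-close to $f_t$.
\end{theorem}

The construction has a parallel in the classification of partially hyperbolic surface endomorphisms by Hall and Hammerlindl \cite{HH}. They tilt the centre direction to one side and use the resulting change of a rotation number to separate the eigenvalues of the linearisation. Coherence then follows. The degenerate linearisations can occur only in the presence of a periodic centre annulus.

A similar comparison can be made on a torus inside the orbit space of a three-dimensional system. Take an invariant centre circle $\sigma$, and divide one half of its unstable manifold by the dynamics. On the resulting torus, the strong unstable direction plays the part of the tilted line field, and its rotation number is, up to sign, that of the map on $\sigma$. If all centre curves on this torus were closed, then the two rotation numbers would have to differ. We use a Dehn twist to create an annulus which traps centre curves, and this allows the rotation numbers to meet while the line fields remain transverse. They meet at a saddle-node bifurcation on $\sigma$. At that moment, the centre curves which spiralled towards $\sigma$ merge at the new fixed point.

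The other ingredients also have precedents. The manifold is of the kind introduced by Bonatti and Langevin \cite{BL} and generalised by Barbot \cite{Bar}. Composing an Anosov flow with Dehn twists to obtain partially hyperbolic maps is due to \cite{BPP,BGP,BGHP}. Those constructions use a flow time which is long compared with the twists, whereas we work at the threshold where a twist cancels the flow. The merging of centre curves at a fixed point with expanding centre appears in \cite{HHU,BGHP}. The incoherence in \cite{BGHP,BFFP} is forced by a pseudo-Anosov mapping class, so it cannot be removed by a deformation.

The paper is arranged as follows. Section \ref{sec:blocks} defines the maps and computes how tangent vectors pass through each piece of the manifold. Theorem \ref{thm:ph} is proved in Section \ref{sec:cones} and Theorem \ref{thm:coherent} in Section \ref{sec:coherent}. We finish with Theorems \ref{thm:incoherent} and \ref{thm:main} in Section \ref{sec:funnels}.

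\section{Blocks and twists}\label{sec:blocks}

In this section, we construct the family $f_t$. It depends on three constants $K$, $L\geq10$ and $K'\geq K$, which will be chosen in this order in Section \ref{sec:cones}.

Let $\bbS=\bbR/2\pi\bbZ$. Give $\bbR P^1\times\bbR P^1\times\bbS$ coordinates $(X,Y,z)$, and write $\xi=\log|X|$ and $\eta=\log|Y|$. Define polar coordinates about $(0,0)$ and about $(\infty,\infty)$ by
\[
(X,Y)=e^{r}(\cos b,\sin b),\qquad (1/X,1/Y)=e^{-r'}(\cos a,\sin a).
\]
A \emph{block} is the complement of the two solid tori $\{r<-L\}$ and $\{r'>L\}$. Take blocks $B_j$ for $j\in\bbZ$. Glue a collar of the boundary $\{r'=L\}$ of $B_j$ to a collar of the boundary $T_{j+1}=\{r=-L\}$ of $B_{j+1}$ by
\begin{equation}\label{eq:glue}
(r,b,z)_{B_{j+1}}=(r'-2L,\,z,\,a)_{B_j}.
\end{equation}
Call the result $\Mh$, and let $M$ be its quotient by the shift $j\mapsto j+4$. This is a closed $3$-manifold. All congruences below are modulo $4$.

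Fix a smooth convex function $\vartheta:\bbR\to\bbR$ which vanishes on $(-\infty,-1]$ and satisfies $\vartheta(s)-\vartheta(-s)=s$. Then $\vartheta(s)=s$ for $s\geq1$, and $\chi=\vartheta'$ increases from $0$ to $1$. For $-1/K\leq t\leq1/2$, let $g^s$ be the flow on $\bbS$ of the vector field
\[
V(z)=t+\tfrac14\bigl(1-\cos(z-\pi/4)\bigr).
\]
Note that $-1/K\leq V\leq1$ and $|V'|\leq1/4$. Define constants
\[
(\alpha_j,\beta_j)=
\begin{cases}
(2\pi,\,0)& j\equiv0,\\
(K+2\pi,\,-K+2\pi)& j\equiv\pm1,\\
(K',\,-K')& j\equiv2,
\end{cases}
\]
and put $\Delta_j=\alpha_j+\beta_j\in2\pi\bbZ$ and $K_j=(\alpha_j-\beta_j)/2$. On the block $B_j$, set
\begin{equation}\label{eq:map}
f_t(X,Y,z)=\bigl(eX,\,eY,\,g^{\kappa_j}(z+\omega_j)\bigr),
\end{equation}
where
\[
\omega_j=\alpha_j\bigl(\vartheta(\xi+1)-\vartheta(\xi)\bigr)+\beta_j\bigl(\vartheta(\eta+1)-\vartheta(\eta)\bigr).
\]
Here $\kappa_j=0$ if $j\not\equiv0$, and for $j\equiv0$,
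\[
\kappa_j=\int_0^1\Bigl(\chi(\xi+s-4)\,\chi(-\eta-s-4)-\chi(-\xi-s-4)\,\chi(\eta+s-4)\Bigr)\,ds.
\]

These functions are smooth, since $\chi$ is constant near $\pm\infty$. Near the boundary of a block, $\kappa_j=0$ and $\omega_j\in2\pi\bbZ$. There the map adds $1$ to $r$ or $r'$ and fixes the other two coordinates. It is therefore compatible with \eqref{eq:glue}, and defines a diffeomorphism of $\Mh$ which descends to $M$. We write $f$ for either map when $t$ is understood.

For $j\equiv0$, the first term of $\kappa_j$ vanishes unless $\xi>2$, and the second vanishes unless $\xi<-3$. In both of these regions $\omega_j\in2\pi\bbZ$. So the rotation and the flow in \eqref{eq:map} never act at the same step.

\begin{lem}\label{lem:reverse}
The maps $B_j\to B_{-j}$ given by $(X,Y,z)\mapsto(1/X,1/Y,z)$ define an involution $\iota$ with $\iota f\iota=f^{-1}$.
\end{lem}

\begin{proof}
This map exchanges $(r,b)$ with $(-r',a)$, so it respects \eqref{eq:glue}. The blocks $B_j$ and $B_{-j}$ have the same constants. Regarding $\omega_j$ and $\kappa_j$ as functions of $(\xi,\eta)$, we have
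\[
\omega_j(-\xi,-\eta)=\Delta_j-\omega_j(\xi-1,\eta-1),\qquad
\kappa_j(-\xi,-\eta)=-\kappa_j(\xi-1,\eta-1).
\]
The first identity follows from $\vartheta(s)-\vartheta(-s)=s$, and the second from the substitution $s\mapsto1-s$. As $\Delta_j\in2\pi\bbZ$, the claim follows from \eqref{eq:map}.
\end{proof}

Each block contains two invariant circles, $\sigma_+$ at $(X,Y)=(\infty,0)$ and $\sigma_-$ at $(X,Y)=(0,\infty)$. No other full orbit stays in the block. Put $(x,y)=(1/X,Y)$ near $\sigma_+$, and $(x,y)=(1/Y,X)$ near $\sigma_-$. In the \emph{chart} $|x|,|y|\leq e^{-6}$ of either circle,
\begin{equation}\label{eq:local}
f(x,y,z)=(x/e,\,ey,\,\psi(z)),\qquad e^{-1/4}\leq\psi'\leq e^{1/4}.
\end{equation}
The map $\psi$ is a rotation if $j\not\equiv0$, and is $g^{\pm1}$ on $\sigma_\pm$ if $j\equiv0$. The stable and unstable manifolds $W^s(\sigma)$ and $W^u(\sigma)$ of one of these circles are injectively immersed surfaces, given locally by $y=0$ and $x=0$.

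Let $O_j\subset\Mh$ be the open set of points whose orbits cross $T_j$. Every point outside the circles lies in some $O_j$. The coordinates $(r,b,z)$ near $T_j$ extend uniquely to coordinates $(r_j,b_j,z_j)$ on $O_j$ in which $f$ is the translation $r_j\mapsto r_j+1$. For a tangent vector $v$ at a point of $O_j$, define
\[
v_j=(v_j^r,v_j^b,v_j^z)=\bigl(dr_j(v),\,db_j(v),\,dz_j(v)\bigr)\in\bbR^3.
\]
This triple is unchanged when $v$ is replaced by $Df(v)$. We use the maximum norm on $\bbR^3$, and also in the charts.

To relate $v_j$ to $v_{j+1}$, we need the function
\[
N(\delta)=\int_{\bbR}\chi(s+\delta-4)\,\chi(-s-4)\,ds.
\]
It vanishes for $\delta\leq6$. It satisfies $0\leq N'\leq1$, with $N'(\delta)=1$ for $\delta\geq10$.

\begin{lem}\label{lem:passage}
Consider a point of $O_j$, and write $b=b_j$. The point lies in $O_{j+1}$ if and only if $b\notin\frac\pi2\bbZ$. In that case, put
\[
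\delta=\log|\cot b|,\qquad p=\frac{1}{|\sin b\cos b|}=2\cosh\delta,\qquad w=-\frac{v_j^b}{\sin b\cos b}.
\]
Then $r_{j+1}=r_j-\log p-2L$ and
\begin{equation}\label{eq:passage}
v_{j+1}=w\,u+Qv_j,\qquad u=(-\cos2b,\;k,\;\sin b\cos b),
\end{equation}
where $\|Qv_j\|\leq14\,p^{1/4}\max\{|v_j^r|,|v_j^z|\}$. If $j\not\equiv0$, then
\[
k=K_j-\tfrac12\Delta_j\cos2b,\qquad Qv_j=(v_j^r,\;v_j^z+\Delta_jv_j^r,\;0).
\]
If $j\equiv0$, then for some $z\in\bbS$ and some $G$ with $|\log G|\leq|\delta|/4$,
\[
k=\begin{cases}
2\pi G\sin^2b+N'(\delta)\,V(b_{j+1})&\text{if }\delta\geq0,\\
2\pi\sin^2b+N'(-\delta)\,V(z)&\text{if }\delta\leq0.
\end{cases}
\]
\end{lem}

\begin{proof}
We may assume that the point lies in $B_j$. Its orbit leaves the block exactly when $X$ and $Y$ are both non-zero, which gives the first claim. In that case $\delta=\xi-\eta$, $r'=r-\log p$ and $da=-db$. Differentiating gives $d\delta(v)=w$ and
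\[
dr'=dr-\cos2b\,d\delta,\qquad d\xi=dr+\sin^2b\,d\delta,\qquad d\eta=dr-\cos^2b\,d\delta.
\]
By \eqref{eq:glue}, $r_{j+1}=r'-2L$ and $z_{j+1}=a$. This accounts for the first and third coordinates of \eqref{eq:passage}.

The coordinate $b_{j+1}$ is the value of $z$ when the orbit leaves the block. The sum of $\omega_j$ along the orbit telescopes to $\alpha_j\xi+\beta_j\eta$ modulo $2\pi$. So for $j\not\equiv0$ we have $b_{j+1}=z_j+\alpha_j\xi+\beta_j\eta$, and differentiating gives the stated formulas.

For $j\equiv0$, the two terms of $\kappa_j$ sum along the orbit to $N(\delta)$ and $-N(-\delta)$. The first acts after all of the non-trivial rotations, and the second acts before them. Hence
\[
b_{j+1}=\begin{cases}
g^{N(\delta)}(z_j+2\pi\xi)&\text{if }\delta\geq0,\\
g^{-N(-\delta)}(z_j)+2\pi\xi&\text{if }\delta\leq0.
\end{cases}
\]
Let $G$ be the derivative of the circle map $g^{N(\delta)}$ or $g^{-N(-\delta)}$ at the point where it is applied. Then $|\log G|\leq|\delta|/4$, so $G\leq p^{1/4}$. Differentiating gives the formula for $k$. It also shows that the middle coordinate of $Qv_j$ is $G(v_j^z+2\pi v_j^r)$ or $Gv_j^z+2\pi v_j^r$, and the bound on $Q$ follows.
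\end{proof}

We call $u$ an \emph{exit vector} of $B_j$. We also allow the limiting values $\delta=\pm\infty$, for which $u=(\mp1,k,0)$. In these cases $k=K_j\mp\Delta_j/2$ if $j\not\equiv0$. If $j\equiv0$, then $k=V(b_{j+1})$ for $\delta=+\infty$, and $k=2\pi+V(z)$ for some $z$ for $\delta=-\infty$. The limiting vectors describe the passage out of a chart.

\begin{lem}\label{lem:chart}
Let $v$ be a tangent vector at a point with $y\neq0$ in the chart of $\sigma_\pm\subset B_j$. Then
\[
v_{j+1}=\mp\frac{dy(v)}{y}\,u+\mathbf e,\qquad\|\mathbf e\|\leq(1+G)\|v\|,
\]
where $u$ is an exit vector with $\delta=\pm\infty$, and $G$ is the derivative of some $g^s$ at some point. If $x=0$ and $v$ is a multiple of $\partial_y$, then $\mathbf e=0$.
\end{lem}

\begin{proof}
In the chart, $r'=\log|y|-\frac12\log(1+x^2y^2)$, and $a$ is locally a constant plus or minus $\arctan(xy)$. Now sum $\omega_j$ and $\kappa_j$ along the forward orbit. If $j\not\equiv0$, then $b_{j+1}$ equals $z+\beta_j\log|y|$ near $\sigma_+$ and $z+\alpha_j\log|y|$ near $\sigma_-$. If $j\equiv0$, then
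\begin{equation}\label{eq:exit}
b_{j+1}=\begin{cases}
g^{-\log|y|-4}(z)&\text{near }\sigma_+,\\
g^{\log|y|+4}(z)+2\pi\log|y|&\text{near }\sigma_-.
\end{cases}
\end{equation}
The lemma follows by differentiating these expressions.
\end{proof}

\section{Partial hyperbolicity}\label{sec:cones}

In this section, we choose the constants and prove Theorem \ref{thm:ph}. The proof uses a cone at each torus $T_j$.

For $\theta>0$, let $C(\theta)=\{v\in\bbR^3:|v^r|,|v^z|\leq\theta|v^b|\}$. For $b\in\bbS$, define the linear form
\[
\ell_b(v)=Kv^b-2\pi\sin(2b)\,v^r.
\]
At a point of $O_j$, put
\[
\Cone_j=\begin{cases}
C(2/K)&j\equiv0,\\
\{v:|\ell_{b_j}(v)|\geq3\|v\|\}&j\equiv1,\\
C(1)&j\equiv2,3.
\end{cases}
\]
Once $K\geq3$, each of these cones contains a line and contains no plane. The term $\sin(2b)$ in $\ell_b$ comes from the twist $\Delta_1=4\pi$. It is this term which keeps the cones invariant when $V$ has a zero.

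\begin{lem}\label{lem:cones}
If $K$ is large enough, then the following hold for all $L\geq10$, all $K'\geq K$ and all $t$.
\begin{enumerate}
\item If $u$ is an exit vector of $B_j$, then every vector within $\|u\|/(10K)$ of $u$ lies in $\Cone_{j+1}$.
\item At a point of $O_j\cap O_{j+1}$, if $v_j\in\Cone_j$, then $v_{j+1}\in\Cone_{j+1}$ and $\|v_{j+1}\|\geq K^{-1}p\|v_j\|$. For $j\equiv2$, the factor $K^{-1}$ may be replaced by $K'/2$.
\item At a point of $O_j\cap O_{j+1}$, if $v_{j+1}\notin\Cone_{j+1}$, then $\|v_{j+1}\|\leq150K\,p^{1/4}\|v_j\|$.
\end{enumerate}
\end{lem}

\begin{proof}
First suppose that $j\not\equiv0$. Then $|k-K_j|\leq2\pi$, and the other two coordinates of $u$ have size at most $1$. This gives (1).

If $j\equiv2$ or $3$ and $v_j\in C(1)$, then $\|v_j\|=|w|/p\leq|w|/2$. By \eqref{eq:passage},
\[
|v_{j+1}^r|,\,|v_{j+1}^z|\leq\tfrac32|w|,\qquad|v_{j+1}^b|\geq(K_j-14)|w|\geq\tfrac34K_j|w|.
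\]
Thus $v_{j+1}\in C(2/K_j)\subset\Cone_{j+1}$, and (2) holds.

If $j\equiv1$, put $\lambda=|\ell_b(v_j)|$ and assume that $\lambda\geq3\|v_j\|$. Then $K|v_j^b|\leq\lambda+2\pi|v_j^r|\leq4\lambda$. The middle coordinate of \eqref{eq:passage} can be written as
\[
v_{j+1}^b=v_j^z-\frac{\ell_b(v_j)-2\pi\cos(2b)\,v_j^b}{\sin b\cos b}.
\]
As $p\geq2$, we get $|v_{j+1}^b|\geq\frac34p\lambda$ for large $K$. The other two coordinates are at most $|v_j^r|+p|v_j^b|\leq\frac14p\lambda$. This proves (2).

Now suppose that $j\equiv0$, and write $\ell=\ell_{b_{j+1}}$. Since $\sin^2b=1/(1+e^{2\delta})$, we have $\|u\|\leq8$. Also
\[
\ell(u)=Kk+2\pi\sin(2b_{j+1})\cos2b.
\]
Put $\phi=z-\pi/4$. Then $\sin2z=\cos2\phi\geq1-4(1-\cos\phi)$, so for $K\geq32\pi$,
\begin{equation}\label{eq:margin}
KV(z)+2\pi\sin2z\geq2\pi-1\qquad\text{for all }z\in\bbS.
\end{equation}
Fix a large constant $D\geq10$, independent of $K$. If $\delta\geq D$, then $N'(\delta)=1$, and both $\sin^2b$ and $G\sin^2b$ are small. By \eqref{eq:margin}, we may choose $D$ so that in this range
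\[
\ell(u)\geq5,\qquad\|u\|\leq1.1,\qquad28\,p^{-3/4}\leq0.8.
\]
If $\delta\leq D$, then $k\geq c-1/K$ for some $c>0$ depending only on $D$. So $\ell(u)\geq100$ once $K$ is large.

For large $K$, a vector $\mathbf e$ with $\|\mathbf e\|\leq\varrho/K$ has $|\ell(\mathbf e)|\leq1.2\varrho$. Therefore
\begin{equation}\label{eq:robust}
\ell(u+\mathbf e)\geq\max\{4,\;3\|u+\mathbf e\|\}
\end{equation}
whenever $\delta\geq D$ and $\varrho\leq0.8$, and whenever $\delta\leq D$ and $\varrho\leq28$. This proves (1).

For (2), take a non-zero $v_j\in C(2/K)$ and scale it so that $w=1$. Then $\|v_j\|=1/p$ and $\|Qv_j\|\leq28\,p^{-3/4}/K$. Hence \eqref{eq:robust} applies to $v_{j+1}=u+Qv_j$. It shows that $v_{j+1}\in\Cone_{j+1}$ and that $\|v_{j+1}\|\geq4/(K+2\pi)\geq1/K$.

Finally, let $j$ be arbitrary and suppose that $v_{j+1}\notin\Cone_{j+1}$. By (1), $\|wu\|\leq10K\|Qv_j\|$. Then (3) follows from the bound on $Q$.
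\end{proof}

Fix $K$ as in Lemma \ref{lem:cones}, and large enough that any zeros of $V$ lie in the interval $(\pi/5,3\pi/10)$. Then choose $L\geq10$ and $K'$ so that
\begin{equation}\label{eq:constants}
e^{4L-1}\geq2(150K)^4,\qquad K'\geq4K^3e^{4L+1}.
\end{equation}
With these choices, the cones separate the vectors which grow faster than $e^{n/2}$ from the others.

\begin{lem}\label{lem:dichotomy}
Let $v$ be a non-zero tangent vector at a point of $O_j$. If $v_j\in\Cone_j$, then $e^{-n/2}\|Df^nv\|$ is unbounded as $n\to+\infty$. If $v_j\notin\Cone_j$, then it is unbounded as $n\to-\infty$.
\end{lem}

\begin{proof}
If the orbit crosses $T_i$, let $n_i$ be the time at which $-L\leq r_i<-L+1$. Then $\|v_i\|$ is uniformly comparable to $\|Df^{n_i}v\|$. Suppose that the orbit crosses both $T_i$ and $T_{i+4}$, and let $\Pi$ be the product of the four values of $p$ in between. By Lemma \ref{lem:passage}, $n_{i+4}-n_i$ differs from $8L+\log\Pi$ by less than $1$. So Lemma \ref{lem:cones} and \eqref{eq:constants} give
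\begin{align}
\|v_{i+4}\|&\geq2\,e^{(n_{i+4}-n_i)/2}\|v_i\|&&\text{if }v_i\in\Cone_i,\label{eq:grow}\\
\|v_{i+4}\|&\leq\tfrac12\,e^{(n_{i+4}-n_i)/2}\|v_i\|&&\text{if }v_{i+4}\notin\Cone_{i+4}.\label{eq:slow}
\end{align}

Suppose that $v_j\in\Cone_j$. Then $v_i\in\Cone_i$ at every later crossing. If there are infinitely many of these, we conclude by \eqref{eq:grow}. Otherwise, let $T_i$ be the last torus crossed. Then $b_i\in\frac\pi2\bbZ$, so the condition $v_i\in\Cone_i$ implies that $v_i^b\neq0$. This means that $v$ is transverse to the stable manifold of the circle to which the orbit converges. By \eqref{eq:local}, it grows like $e^n$.

Suppose instead that $v_j\notin\Cone_j$. Then $v_i\notin\Cone_i$ at every earlier crossing. If there are infinitely many of these, we conclude by \eqref{eq:slow}. Otherwise the backward orbit converges to a circle, and eventually lies in the set $x=0$ of its chart. By Lemma \ref{lem:chart} and Lemma \ref{lem:cones}(1), the backward iterates of $v$ in this chart are not multiples of $\partial_y$. Then \eqref{eq:local} gives $\|Df^{-n}v\|\geq c\,e^{-n/4}$ for some $c>0$ and all large $n$, which is enough.
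\end{proof}

We use the following criterion of Sacker and Sell \cite{SS}; see also \cite{Man}. Let $A$ be an automorphism of a vector bundle, covering a homeomorphism of a compact metric space. Suppose that no non-zero vector has a bounded $A$-orbit. Then $A$ is uniformly hyperbolic over each minimal set. If the unstable bundles over the minimal sets all have the same rank, then $A$ is uniformly hyperbolic over the whole space.

\begin{prop}\label{prop:ph}
The map $f$ is absolutely partially hyperbolic. At a point of $O_j$, a non-zero vector $v$ satisfies $v_j\in\Cone_j$ if $v\in E^u$, and $v_j\notin\Cone_j$ if $v\in E^{cs}$. The surfaces $W^s(\sigma)$ and $W^u(\sigma)$ are tangent to $E^{cs}$ and $E^{cu}$ respectively.
\end{prop}

\begin{proof}
Apply the criterion to $A=e^{-1/2}Df$ on $TM$. Over the circles, \eqref{eq:local} shows that $A$ is hyperbolic with unstable bundle of rank one. Over all other points, Lemma \ref{lem:dichotomy} shows that there are no bounded orbits. It also shows that the unstable space of $A$ lies in $\Cone_j$, while the stable space meets $\Cone_j$ only at zero. These spaces therefore have dimensions at most one and two. So the unstable rank is one over every minimal set, and $A$ has a hyperbolic splitting $TM=E^{cs}\oplus E^u$.

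By Lemma \ref{lem:reverse}, $e^{-1/2}Df^{-1}$ has a hyperbolic splitting $E^{cu}\oplus E^s$, where $E^s=D\iota(E^u)$ and $E^{cu}=D\iota(E^{cs})$. Comparing growth rates gives $E^s\subset E^{cs}$ and $E^u\subset E^{cu}$. With $E^c=E^{cs}\cap E^{cu}$, we obtain a splitting whose rates for large $n$ are separated by $e^{-n/2}$ and $e^{n/2}$. The last claim follows from \eqref{eq:local}.
\end{proof}

Let $Z\subset\Mh$ be the union of the stable manifolds of all of the circles. This is the set of points whose forward orbits meet only finitely many blocks.

\begin{lem}\label{lem:dense}
Every non-trivial unstable arc meets $Z$. In particular, $Z$ is dense.
\end{lem}

\begin{proof}
Suppose that a compact unstable arc $J$ misses $Z$. Then $J\subset O_j$ for all large $j$, and so $b_j$ takes no value in $\frac\pi2\bbZ$ on $J$. Let $v$ be a unit tangent field along $J$. For $j\equiv2$, we have $v_j\in C(1)$, so $|db_j(v)|=\|v_j\|$. By \eqref{eq:grow}, this tends to infinity uniformly on $J$. Thus $b_j$ is monotone along $J$, and its variation exceeds $\pi/2$ for some $j$. This is a contradiction.
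\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ph}]
By Proposition \ref{prop:ph}, only chain transitivity remains. For $t\geq0$ we have $V\geq0$, with at most one zero, so $f$ is chain transitive on each circle. In $O_{j+1}$, the unstable manifolds of the circles of $B_j$ are unions of level sets of $z_{j+1}$. The stable manifolds of the circles of $B_{j+1}$ are unions of level sets of $b_{j+1}$. Each of the former therefore meets each of the latter, and all eight circles of $M$ lie in one chain class. By Lemmas \ref{lem:dense} and \ref{lem:reverse}, every point is joined to this class by pseudo-orbits in both directions.
\end{proof}

\section{Coherence and plaque expansivity}\label{sec:coherent}

This section is devoted to Theorem \ref{thm:coherent}, and we assume throughout that $t>0$. The assumption is used in the following estimate.

\begin{lem}\label{lem:lipschitz}
There is $C_t>0$ such that in the chart of each circle,
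\[
|dy(v)|\leq C_t\,|y|\,\|v\|\qquad\text{for all }v\in E^{cs}.
\]
\end{lem}

\begin{proof}
Where $y=0$, this holds because $W^s(\sigma)$ is tangent to $E^{cs}$. Suppose that $y\neq0$ and $v\neq0$. Since $t\leq V\leq1$, we have
\[
(g^s)'(z)=\frac{V(g^s(z))}{V(z)}\leq\frac1t
\]
for all $s$ and $z$. So the error in Lemma \ref{lem:chart} is at most $(1+1/t)\|v\|$. The exit vector there has norm at least $1$, and $v_{j+1}\notin\Cone_{j+1}$. Lemma \ref{lem:cones}(1) then gives $|dy(v)/y|\leq10K(1+1/t)\|v\|$.
\end{proof}

\begin{lem}\label{lem:saturated}
Let $c$ be a $C^1$ curve in $\Mh$ which is tangent to $E^{cs}$ and meets $W^s(\sigma)$. Then $c$ lies in $W^s(\sigma)$, and is continuous in the intrinsic topology of this surface.
\end{lem}

\begin{proof}
Suppose that $c(s_0)\in W^s(\sigma')$ for some circle $\sigma'$. For large $n$, the point $f^nc(s_0)$ lies in the interior of the chart of $\sigma'$, with $y=0$. By Lemma \ref{lem:lipschitz} and Gr\"onwall's inequality, $y=0$ at $f^nc(s)$ for all $s$ near $s_0$. Hence $c^{-1}(W^s(\sigma'))$ is open, and $c$ is intrinsically continuous on it.

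Say $\sigma\subset B_j$. Let $Z_j$ be the closed set of points whose forward orbits stay in $\bigcup_{i\leq j}B_i$. It is the disjoint union of the stable manifolds of the circles in these blocks. So $c^{-1}(Z_j)$ is non-empty, open and closed, and is therefore the whole parameter interval. This interval is now partitioned into the open sets $c^{-1}(W^s(\sigma'))$, so only one of them is non-empty.
\end{proof}

We thus have a dense family of surfaces which no curve tangent to $E^{cs}$ can cross. This forces unique integrability everywhere.

\begin{prop}\label{prop:foliation}
The bundle $E^{cs}$ is uniquely integrable.
\end{prop}

\begin{proof}
About any point, choose coordinates $\mathbb D\times(-2,2)$, where $\mathbb D$ is the unit disc, in which the planes of $E^{cs}$ have slope at most $1/10$. Consider a point of $Z$ with height in $(-1,1)$. By Peano's theorem, each segment in $\mathbb D$ starting below this point lifts to a curve through it tangent to $E^{cs}$. By Lemma \ref{lem:saturated}, these lifts lie in one of the surfaces $W^s(\sigma)$. That surface projects to $\mathbb D$ by a local diffeomorphism, so the lifts sweep out a graph over $\mathbb D$. Call such a graph a \emph{$Z$-plaque}. Lemma \ref{lem:saturated} also shows that a curve in the box which is tangent to $E^{cs}$ and meets a $Z$-plaque is contained in it.

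The $Z$-plaques are uniformly Lipschitz, and $Z$ is dense. So they meet each vertical line in a set which is dense in $(-1,1)$. By the Arzel\`a--Ascoli theorem, each point of $\mathbb D\times(-1,1)$ lies on a limit of $Z$-plaques. Such a limit is a $C^1$ graph tangent to $E^{cs}$.

Now take two curves in $\mathbb D\times(-1,1)$ which are tangent to $E^{cs}$, start at the same point, and have the same projection to $\mathbb D$. If their heights differ at some time, then a $Z$-plaque passes strictly between them at that time. By the intermediate value theorem, one of the curves meets this plaque. It then lies in the plaque, which is absurd. So the two curves coincide.

It follows that the graph through each point is unique, and that it contains, locally, every curve through that point tangent to $E^{cs}$. Uniqueness and compactness imply that the graph depends continuously on the point. These graphs are the plaques of the required foliation.
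\end{proof}

Call this foliation $\F^{cs}$. By uniqueness, it is invariant and descends to $M$. It is also plaque expansive, in the following one-sided sense.

\begin{prop}\label{prop:plaque}
There is $\eps>0$ with the following property. Let $(m_n)_{n\geq0}$ and $(m_n')_{n\geq0}$ be pseudo-orbits whose jumps are along paths of length less than $\eps$ in leaves of $\F^{cs}$. If $\operatorname{dist}(m_n,m_n')<\eps$ for all $n\geq0$, then $m_0$ and $m_0'$ lie in a common plaque of $\F^{cs}$.
\end{prop}

\begin{proof}
Lift both sequences to $\Mh$. Let $J_n$ be the short unstable arc from $m_n$ to the plaque of $\F^{cs}$ through $m_n'$. The local holonomy of $\F^{cs}$ carries $f(J_n)$ homeomorphically onto $J_{n+1}$. Suppose that $J_0$ is non-trivial. By Lemma \ref{lem:dense}, it contains two distinct points of $Z$. Following them gives distinct points $q_n,q_n'\in J_n$. Each of these two sequences is a pseudo-orbit whose jumps are along paths of length $O(\eps)$ in leaves of $\F^{cs}$.

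By Lemma \ref{lem:saturated}, the points $q_n$ all lie in the stable manifold of one circle, so the index of their block is bounded above. For small $\eps$, a pseudo-orbit cannot cross a torus $T_j$ backwards. Hence $q_n$ eventually stays in one block.The maximal invariant set of a block is $\sigma_+\cup\sigma_-$. By compactness, if $\eps$ is small, then $q_n$ eventually stays well inside the chart of one circle. There $f$ multiplies $|y|$ by $e$. By Lemma \ref{lem:lipschitz}, a jump changes $|y|$ by a factor of $e^{O(\eps)}$. So $y(q_n)=0$ for all large $n$.

The same holds for $q_n'$, in the same chart. But the short unstable arc $J_n$ is transverse to $\{y=0\}$, and cannot meet it twice. Thus $J_0$ is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:coherent}]
By Lemma \ref{lem:reverse}, $\F^{cu}=\iota(\F^{cs})$ has the corresponding properties for $E^{cu}$ and $f^{-1}$. A curve tangent to $E^c$ lies in a leaf of each foliation, so $E^c$ is uniquely integrable. Two nearby bi-infinite pseudo-orbits which respect the centre foliation begin in a common plaque of both $\F^{cs}$ and $\F^{cu}$, and hence in a common centre plaque. All three foliations are thus plaque expansive. The final claim follows by applying \cite[Theorem 7.1]{HPS} to each of them.
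\end{proof}

\section{Merging centre curves}\label{sec:funnels}

We now take $t\leq0$ and prove Theorem \ref{thm:incoherent}. We begin by isolating the obstruction.

Let $h$ be the lift to $\Mh$ of a partially hyperbolic diffeomorphism of $M$, and let $I$ be an open interval containing $[-\pi/4,\pi/6]$. A \emph{funnel} for $h$ is a $C^1$ immersion $\varphi:\bbR\times I\to\Mh$, tangent to $E^{cu}$, with the following properties.
\begin{enumerate}
\item There is a point $q$ such that $\varphi(r,b)\to q$ uniformly as $r\to-\infty$.
\item The centre direction pulls back to a line field $db=S(r,b)\,dr$ with $S(r,-\pi/4)<0<S(r,\pi/6)$ for all $r$.
\item Every centre curve through a point $\varphi(r,b)$ lies, near that point, in the image of a small neighbourhood of $(r,b)$.
\end{enumerate}

\begin{lem}\label{lem:funnel}
If $h$ has a funnel, then neither $E^c$ nor $E^{cs}$ is tangent to a foliation.
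\end{lem}

\begin{proof}
Suppose that $\F$ is a foliation tangent to one of these bundles. Then $\F$ pulls back to a one-dimensional foliation of $\bbR\times I$ tangent to the line field in (2). For $E^c$ this follows from (3), and for $E^{cs}$ it follows from transversality.

Take a point of the strip $\Sigma=\bbR\times[-\pi/4,\pi/6]$, and follow its leaf in the direction of decreasing $r$. By (2), the leaf stays in $\Sigma$ and continues to $r=-\infty$. By (1), its image converges to $q$. This image eventually stays in a foliation box of $\F$ about $q$, and hence in a single plaque, which must contain $q$. So all of $\varphi(\Sigma)$ lies in the leaf of $\F$ through $q$. This is impossible, as that leaf is either a curve or a surface transverse to $\varphi$.
\end{proof}

\begin{prop}\label{prop:funnel}
For $t\leq0$, the map $f_t$ has a funnel. For $t<0$, so does every diffeomorphism $C^1$-close to $f_t$.
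\end{prop}

\begin{proof}
Let $W$ be the component of $W^u(\sigma_+)\setminus\sigma_+$ on which $y>0$, where $\sigma_+\subset B_0$. It is a level set of $z_1$, and $(r,b)=(r_1,b_1)$ are coordinates on it. Let $I=(-\pi/3,\pi/5)$, and let $\varphi$ be the corresponding parametrisation of part of $W$. By \eqref{eq:exit}, for very negative $r$ it is given in the chart by
\[
\varphi(r,b)=\bigl(0,\;e^{r+2L},\;g^{r+2L+4}(b)\bigr).
\]

Since $t\leq0$, the function $V$ has a zero. Let $z_*$ be its largest zero in $(\pi/5,3\pi/10)$. The closure of $I$ lies in the open arc of $\{V>0\}$ which begins at $z_*$. So $g^s(b)\to z_*$ from above as $s\to-\infty$, uniformly for $b\in I$. This gives (1), with $q=(0,0,z_*)$.

Let $v$ be a non-zero centre vector at a point of $W$. It is tangent to $W$, so $v_1^z=0$. By Proposition \ref{prop:ph},
\[
\bigl|Kv_1^b-2\pi\sin(2b)\,v_1^r\bigr|<3\max\{|v_1^r|,|v_1^b|\}.
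\]
As $K>2\pi+3$, this forces $|v_1^b|<|v_1^r|$. The centre direction is therefore of the form $db=S\,dr$, where
\[
|KS-2\pi\sin2b|<3.
\]
At $b=-\pi/4$ we have $2\pi\sin2b=-2\pi$, and at $b=\pi/6$ we have $2\pi\sin2b=\pi\sqrt3>3$. This gives (2).

For (3), note that $E^c(q)$ is spanned by $\partial_z$. So near $q$, the length of a centre arc is at most twice the variation of $z$ along it. Take a centre arc through $\varphi(r,b)$. After shortening the arc and iterating backwards, we may assume that it lies near $q$, and that $z$ takes values in a small interval $(z_*,z_*+\eps)$ along it. This interval is mapped into itself by $g^{-1}$, and the backward orbit of $\varphi(r,b)$ stays near $q$. By induction, all backward iterates of the arc have length at most $2\eps$ and remain in the chart. Since $f^{-1}$ multiplies $x$ by $e$, we have $x=0$ on the arc. This gives (3).

Now let $t<0$. Then $V'(z_*)>0$, so $q$ is a hyperbolic fixed point with expanding centre, and $\varphi$ takes values in its two-dimensional unstable manifold. Let $h$ be $C^1$-close to $f_t$, and let $q_h$ be the continuation of $q$. The surface $W^u(q_h)$ is tangent to the bundle $E^{cu}$ of $h$, and is $C^1$-close to $W^u(q)$ on compact sets.

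Shrink $I$ slightly. On $[0,2]\times I$, choose an immersion $\varphi_h$ into $W^u(q_h)$ which is $C^1$-close to $\varphi$. By interpolating with a bump function, we may arrange that
\[
\varphi_h(r+1,b)=h\bigl(\varphi_h(r,b)\bigr)
\]
wherever both sides are defined. Extend $\varphi_h$ to $\bbR\times I$ by this relation. Then (1) holds with limit $q_h$.

The centre direction of $h$ is $C^0$-close to that of $f_t$, so (2) holds for $0\leq r\leq1$. By invariance, it holds for all $r$. Finally, $h^{-1}$ contracts centre arcs near $q_h$. So a short centre arc through a point of $W^u_{\mathrm{loc}}(q_h)$ lies in this local unstable manifold, and (3) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:incoherent}]
A foliation of $M$ lifts to $\Mh$. So Lemma \ref{lem:funnel} and Proposition \ref{prop:funnel} give the result for $E^c$ and $E^{cs}$. The map $h\mapsto\iota h^{-1}\iota$ is continuous in the $C^1$ topology and fixes $f_t$. It exchanges the roles of $E^{cs}$ and $E^{cu}$, which gives the result for $E^{cu}$.
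\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The maps $f_t$ depend smoothly on $t$, and by Theorem \ref{thm:ph} they lie in one connected component of the partially hyperbolic diffeomorphisms of $M$. By Theorem \ref{thm:coherent}, the maps $f_t$ with $t>0$ are dynamically coherent. They converge in the $C^\infty$ topology to $f_0$, which has no centre foliation by Theorem \ref{thm:incoherent}.

The two open sets are small connected neighbourhoods of $f_{1/2}$ and of $f_{-1/K}$. Plaque expansivity holds throughout the first by \cite[Theorem 7.1]{HPS}.
\end{proof}

\end{document}
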